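\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\I}{\mathcal{I}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{IDLA on Critical Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of internal diffusion limited aggregation (IDLA) on large critical percolation clusters, on the triangular lattice and in high dimensions. Given the cluster, the aggregate is asymptotically deterministic. It fills the set of prescribed mass that minimizes an electrostatic energy on the limit of the cluster, which is a $\mathrm{CLE}_6$ gasket or a continuum random tree. We prove both an inner and an outer bound. On the planar incipient infinite cluster, the aggregate of $k$ particles, rescaled by a factor $k^{48/91+o(1)}$, converges in law to a random compact set.
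\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and discussion}

IDLA grows a random set in a graph with a root $o$. Put $\I(0)=\emptyset$. To obtain $\I(k)$, run a new simple random walk from $o$ and add to $\I(k-1)$ the first vertex it visits outside that set. On a finite graph the growth stops when every vertex is occupied.

The model goes back to Diaconis and Fulton \cite{DF}. Lawler, Bramson and Griffeath \cite{LBG} proved that its limit shape on $\mathbb Z^d$ is a Euclidean ball. Shellef \cite{She} proved the inner bound of this theorem on the infinite cluster of supercritical percolation, and Duminil-Copin, Lucas, Yadin and Yehudayoff \cite{DLYY} added the outer bound. So disorder above $p_c$ leaves no trace in the shape. The proof in \cite{She} compares the Green function with that of Brownian motion, and uses a Harnack inequality to make the comparison pointwise.

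This paper treats $p=p_c$, where neither tool is available. The cluster stays random on all scales, there is no explicit function to compare with, and small balls have no uniform regularity. What is known, by very recent work, is that the cluster converges as an electrical network. This is due to \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} in the plane and to Blanc-Renaudie and Hutchcroft \cite{BH} in high dimensions. Croydon \cite{Cro} showed that such convergence determines the limit of the random walk. We show that it also determines the limit of the empirical measure of IDLA, with no further assumption.

A limit for the measure is not yet a shape theorem, for two reasons. The limiting density might lie strictly between zero and one, as one expects on a spherically symmetric tree with much of its mass on the leaves. Also, a negligible number of particles might build a long tentacle. Most of the paper is spent excluding these two possibilities on critical clusters.

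The closest earlier work is the following. Levine and Peres \cite{LP} described scaling limits of IDLA on $\mathbb Z^d$ by an obstacle problem, whose solution is known in potential theory as partial balayage \cite{GS}. Shape theorems on Sierpi\'nski gaskets appear in \cite{CHST,FHKS}. Bou-Rabee and Gwynne \cite{BG} proved that IDLA on mated-CRT maps converges to harmonic balls of Liouville quantum gravity, and we borrow that name for our limit sets. To our knowledge, no shape theorem was known on a critical percolation cluster.

\subsection{Assumptions and statement}\label{sub:statement}

Let $G_n$ be finite connected graphs with vertex sets $V_n$ and roots $o_n$. Write $\Reff$ for effective resistance with unit conductances. Given $a_n>0$ and $b_n\to\infty$, put $R_n=\Reff/a_n$, and let $\mu_n$ be counting measure on $V_n$ divided by $b_n$. Our one general assumption is:
\begin{enumerate}
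\item[(A)] $(V_n,R_n,\mu_n,o_n)$ converges in the rooted Gromov--Hausdorff--Prokhorov topology to a compact space $(F,R,\mu,o)$ with $\mu(F)>0$.
\end{enumerate}
We embed all these spaces isometrically in one compact space, whose metric we also call $R$. Then $V_n\to F$ in Hausdorff distance, $\mu_n\to\mu$ weakly and $o_n\to o$. If the graphs come with maps $\pi_n:V_n\to\mathbb R^d$, we also require a continuous $\pi:F\to\mathbb R^d$ with $\pi_n(x_n)\to\pi(x)$ whenever $x_n\to x$. Random graphs converging in law are coupled so as to converge almost surely.

For a signed measure $\nu$ define
\begin{gather*}
g(x,y)=\tfrac12\bigl(R(o,x)+R(o,y)-R(x,y)\bigr),\\
\Phi_\nu(x)=\int g(x,y)\,d\nu(y),\qquad \J(\nu)=\int\Phi_\nu\,d\nu .
\end{gather*}
For $t>0$, let $\nu_t$ minimize the energy $\J$ among measures $0\le\nu\le\mu$ of total mass $t\wedge\mu(F)$. Put
\[
u_t=\max_F\Phi_{\nu_t}-\Phi_{\nu_t},\qquad H_t=\{x\in F:u_t(x)>0\}.
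\]
The formula defines $u_t$ on the whole ambient space. We call the open set $H_t$ the \emph{harmonic ball}. Let $A^n_t=\I(\lceil tb_n\rceil)$ be the aggregate on $G_n$, and let $\nu^n_t$ be the restriction of $\mu_n$ to it.

\begin{thm}\label{thm:general}
Assume \textup{(A)}. The minimizer $\nu_t$ is unique and agrees with $\mu$ on $H_t$. Both $\nu_t$ and $u_t$ are continuous and increasing in $t$. For every $\gamma>0$, with probability tending to one, the following holds for all $t>0$: the Prokhorov distance between $\nu^n_t$ and $\nu_t$ is less than $\gamma$, and
\[
\{x\in V_n:u_t(x)>\gamma\}\subset A^n_t .
\]
\end{thm}

We apply this to two models, described fully in subsections \ref{sub:plane} and \ref{sub:high}.
\begin{enumerate}
\item[(P)] For a fixed $m$, $G_n$ is the $m$-th largest cluster of critical site percolation in an $n\times n$ box of the triangular lattice. The roots are any vertices $o_n\to o$ chosen independently of the walks given the configuration.
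\item[(H)] $G_n$ is the critical bond percolation cluster of the origin in $\mathbb Z^d$, $d$ large, conditioned to have at least $n^2$ vertices.
\end{enumerate}
Our main result is a shape theorem for both. We write $d_H$ for Hausdorff distance.

\begin{thm}\label{thm:main}
In cases \textup{(P)} and \textup{(H)}, the following hold in addition to Theorem \ref{thm:general}.
\begin{enumerate}
\item[(a)] Almost surely, $\nu_t=\mu|_{H_t}$ for all $t>0$. In particular $\mu(H_t)=t\wedge\mu(F)$.
\item[(b)] The map $t\mapsto\pi(\overline{H_t})$ is almost surely continuous, and
\[
\sup_{t>0}d_H\bigl(\pi_n(A^n_t),\pi(\overline{H_t})\bigr)\to0\quad\text{in probability.}
\]
In case \textup{(H)}, also $\sup_t d_H(A^n_t,\overline{H_t})\to0$ in the resistance metric.
\end{enumerate}
\end{thm}

By (a), the inner bound of Theorem \ref{thm:general} accounts for all but a vanishing fraction of the particles as $\gamma\to0$. Part (b) is the outer bound.

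The critical counterpart of the infinite cluster is Kesten's incipient infinite cluster (IIC) \cite{Kes}. On the triangular lattice, let $\alpha(n)$ be the probability of an open path from $0$ to distance $n$. Let $r_k=\min\{n:n^2\alpha(n)\ge k\}$, so that $r_k=k^{48/91+o(1)}$ by \cite{LSW}.

\begin{thm}\label{thm:iic}
For IDLA from $0$ on the IIC of the triangular lattice, the pair
\[
\Bigl(r_k^{-1}\I(k),\ k^{-1}\sum_{x\in\I(k)}\delta_{x/r_k}\Bigr)
\]
converges in law, in the Hausdorff and weak topologies, to a pair $(\mathcal K,\mathfrak m)$. Here $\mathfrak m$ is a non-atomic probability measure with compact support $\mathcal K$, and $P(x\in\mathcal K)=0$ for every $x\ne0$. In particular there is no deterministic limit shape.

If $\I'$ is a conditionally independent copy of $\I$ on the same cluster, then $|\I(k)\triangle\I'(k)|/k$ and $d_H(\I(k),\I'(k))/r_k$ tend to zero in probability.
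\end{thm}

\subsection{Outline}

The next two subsections list the facts about percolation that we quote. In section \ref{sec:odometer} we show that on any finite graph the aggregate nearly satisfies the Euler--Lagrange condition for $\J$, and deduce Theorem \ref{thm:general}. In section \ref{sec:upper} we exclude tentacles by showing that a walk cannot travel far inside a set of small volume. In section \ref{sec:sharp} we prove that $\nu_t$ has no mass outside $H_t$, which completes Theorem \ref{thm:main}. Section \ref{sec:iic} passes to the IIC.

\begin{rem}
We obtain no rate of convergence in Theorems \ref{thm:main} and \ref{thm:iic}. The restriction to (P) and (H) comes from the available convergence theorems for the cluster. Theorem \ref{thm:general} will apply in any other dimension in which (A) is established.
\end{rem}

\subsection{Convergence of planar clusters}\label{sub:plane}

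Identify the vertices of the triangular lattice with $\mathbb Z^2$, and measure distance in the supremum norm $|\cdot|$, so that neighbors are at distance one. Each vertex is open or closed with probability $1/2$. A cluster of $D_n=\{0,\dots,n-1\}^2$ is a maximal connected subset of one color, and clusters are ordered by decreasing Euclidean diameter. Put $b_n=n^2\alpha(n)$ and $\pi_n(x)=x/n$.

\begin{enumerate}
\item[(P1)] \cite[Theorem 1.1]{DMMY} There are $a_n$ such that, for each $m$, the $m$-th cluster $(V_n,R_n,\mu_n,\pi_n)$ converges in law to $(F,R,\mu,\pi)$. Here $F$ is the $m$-th gasket of a nested $\mathrm{CLE}_6$, $R$ is its resistance metric, and $\mu$ is a multiple of the gasket measure, which has full support. The same $F,\mu,\pi$ arise if $R_n$ is replaced by the path metric, the least rescaled diameter of a path joining two vertices.
\item[(P2)] \cite{Nol} An annulus with radii $r<s$ has an open crossing with probability at most $C\alpha(s)/\alpha(r)$, and also at most $C(r/s)^c$. For each $\eta>0$, the number of clusters of $D_n$ with diameter at least $\eta n$ is tight.
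\item[(P3)] \cite[Proposition 4.9]{GPS} The function $\alpha$ is regularly varying of index $-5/48$.
\item[(P4)] \cite{Kes} The number of vertices in a box of side $\ell$ that are joined to distance $\eta\ell$ has second moment at most $C(\eta)b_\ell^2$. (This also follows from (P2) and (P3).)
\item[(P5)] \cite{Kes}, \cite[Section 5]{GPS} Let $P_s$ be percolation conditioned on an open path from $0$ to distance $s$. Restricted to $\{|x|\le r\}$, it is within $C(r/s)^c$ of the IIC measure in total variation.
\end{enumerate}

\subsection{Convergence of high-dimensional clusters}\label{sub:high}

We take $d$ large enough for the following results to apply. Put $b_n=n^2$ and $\pi_n(x)=x/\sqrt n$.

\begin{enumerate}
\item[(H1)] \cite{BH} With $a_n$ a constant multiple of $n$, assumption (A) holds in law, jointly with $\pi_n$. Up to constant factors, $(F,R,\mu,o)$ is the Brownian continuum random tree under It\^o's measure conditioned on $\mu(F)\ge1$, and $\pi$ is its Brownian embedding.
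\item[(H2)] \cite[Theorem 1.3]{KN}, \cite{BA} For a subgraph $G$ of $\mathbb Z^d$, let $B_G(y,r)$ and $\partial B_G(y,r)$ be the ball and sphere of radius $r$ for the graph distance along open edges of $G$. At $p_c$, without conditioning,
\[
E|B_{\mathbb Z^d}(0,r)|\le Cr,\qquad \sup_{G,y}P(\partial B_G(y,r)\ne\emptyset)\le C/r,
\]
and the cluster of $0$ has at least $n^2$ vertices with probability at least $c/n$.
\end{enumerate}

\section{Pointwise bounds on the odometer}\label{sec:odometer}

Throughout, $c$ and $C$ are positive constants whose values may change. On a finite connected graph put
\[
\Delta f(x)=\sum_{y\sim x}(f(y)-f(x)),\qquad \En(f)=\sum_{\{x,y\}\in E}(f(x)-f(y))^2 .
\]
We use the inequality $|f(x)-f(y)|^2\le\Reff(x,y)\En(f)$ repeatedly. The first lemma is a standard covering estimate (compare \cite{Cro}).

\begin{lem}\label{lem:cutoff}
Suppose the vertices are partitioned into $p$ sets of resistance diameter at most $r/16$. If $\Reff(x,y)\ge r$ for all $x\in U$ and $y\in U'$, there is a function $0\le f\le1$, equal to $1$ on $U$ and $0$ on $U'$, with $\En(f)\le4p^2/r$. Consequently, if $\Reff(y,w)\ge r$ for all $w\in W$, then for every $x$
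\begin{equation}\label{eq:hit}
P_x(\text{the walk hits $W$ before $y$})^2\le 4p^2\,\Reff(x,y)/r .
\end{equation}
\end{lem}

\begin{proof}
Choose a point $x_i\in U$ in each part that meets $U$, and a point $y_j\in U'$ in each part that meets $U'$. The voltage $v_{ij}$ equal to $1$ at $x_i$ and $0$ at $y_j$ has energy at most $1/r$, so it oscillates by at most $1/4$ on each part. Let $f_{ij}$ be $2v_{ij}-1/2$ truncated to $[0,1]$. It equals $1$ on the part of $x_i$ and $0$ on the part of $y_j$. Take $f=\max_i\min_jf_{ij}$, whose energy is at most $\sum_{i,j}\En(f_{ij})$.

The probability in \eqref{eq:hit}, as a function of $x$, has the least energy among functions equal to $0$ at $y$ and $1$ on $W$. This gives \eqref{eq:hit}.
\end{proof}

Let $g_0$ be defined like $g$, with $\Reff$ in place of $R$. It is the Green function killed at $o$, so $\Delta g_0(x,\cdot)=\delta_o-\delta_x$. Put
\[
\phi_k(x)=\sum_{y\in\I(k)}g_0(x,y),\qquad v_k=\max\phi_k-\phi_k .
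\]
For every outcome of the process, and $k$ at most the number of vertices,
\begin{equation}\label{eq:poisson}
v_k\ge0,\qquad \Delta v_k=\mathbf 1_{\I(k)}-k\delta_o .
\end{equation}
Run the particles in continuous time, crossing each edge at rate one. This does not change the law of $\I$. The \emph{odometer} $U_k(x)$ is the total time the first $k$ particles spend at $x$ before they stop. It increases in $k$ and vanishes outside $\I(k)$. The next lemma is in the spirit of the Green function method of \cite{LBG}.

\begin{lem}\label{lem:odometer}
On a connected graph with $N\ge2$ vertices and resistance diameter $D$, with probability at least $1-N^{-2}$,
\[
\max_{k\le N}\max_x|v_k(x)-U_k(x)|\le CD\sqrt{N\log N},
\]
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $Y_j$ be the vertex where particle $j$ stops, and $\ell_j(y)$ the time it spends at $y$. By Dynkin's formula,
\[
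\xi_j(x)=g_0(x,Y_j)-\ell_j(o)+\ell_j(x)
\]
has mean zero given the earlier particles. Some vertex $w$ is still unoccupied, and the particle stops no later than it hits $w$. So $\ell_j(y)$ is dominated by an exponential variable of mean $\Reff(y,w)\le D$. Since $0\le g_0\le D$, the conditional expectation of $\exp(|\xi_j(x)|/4D)$ is at most $3$. Hence that of $\exp(s\xi_j(x)/D)$ is at most $\exp(Cs^2)$ for $|s|\le1/8$.

Put $M_k=\xi_1+\dots+\xi_k$. Doob's inequality with $s=\pm\frac18\sqrt{(\log N)/N}$, and a union bound over $x$, give $\max_{k,x}|M_k(x)|\le CD\sqrt{N\log N}$ with the stated probability. Finally, $\phi_k=U_k(o)-U_k+M_k$. Also $\min U_k=0$, because $U_k(Y_k)=0$. So $|v_k-U_k|\le2\max|M_k|$.
\end{proof}

\begin{lem}\label{lem:definite}
Assume \textup{(A)}. If $\nu,\nu'$ are finite measures on $F$ of equal mass, then $\J(\nu-\nu')\ge0$, with equality only if $\nu=\nu'$.
\end{lem}

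\begin{proof}
Approximate $\nu,\nu'$ weakly by measures $\nu_n,\nu_n'$ on $V_n$ of that same mass. Put $\sigma_n=\nu_n-\nu'_n$ and $\phi=\int g_0(\cdot,y)\,d\sigma_n(y)$. Then $-\Delta\phi=\sigma_n$, so $\En(\phi)/a_n\to\J(\nu-\nu')$, which is therefore non-negative. Moreover $|\int f\,d\sigma_n|^2\le\En(f)\En(\phi)$ for every $f$.

Suppose $\J(\nu-\nu')=0$, and fix a compact $K\subset F$ and $r>0$. By compactness, the number of parts needed in Lemma \ref{lem:cutoff} at the scale $ra_n$ is bounded in $n$. So there are $0\le f_n\le1$ with $a_n\En(f_n)$ bounded, equal to $1$ within $r$ of $K$ and to $0$ beyond $2r$. Then $\int f_n\,d\sigma_n\to0$, so $\nu(K)\le\nu'(\{R(\cdot,K)\le2r\})$. Letting $r\to0$ gives $\nu\le\nu'$, and hence equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Write $u_\nu=\max_F\Phi_\nu-\Phi_\nu$. Call $\nu$ \emph{balanced} if
\[
0\le\nu\le\mu\qquad\text{and}\qquad\int u_\nu\,d(\mu-\nu)=0 .
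\]
If $\nu$ is balanced and $0\le\nu'\le\mu$ has the same mass, then
\[
\int\Phi_\nu\,d(\nu'-\nu)=\int u_\nu\,d(\nu-\nu')=\int u_\nu\,d(\mu-\nu')\ge0 .
\]
So $\J(\nu')\ge\J(\nu)+\J(\nu'-\nu)$. By Lemma \ref{lem:definite}, a balanced measure is the unique minimizer for its mass.

Now take any $t_n\to t\in[0,\infty]$, and any outcomes of IDLA on $G_n$ that satisfy the bound of Lemma \ref{lem:odometer}. Put $k=\lceil t_nb_n\rceil\wedge|V_n|$ and $u^n=v_k/(a_nb_n)$. Let $\nu$ be a subsequential weak limit of $\nu^n_{t_n}$. Then $\nu\le\mu$, and its mass is $t\wedge\mu(F)$. Since $g$ is Lipschitz in both variables and in the root, $\max_{V_n}|u^n-u_\nu|\to0$ along the subsequence. By Lemma \ref{lem:odometer},
\begin{equation}\label{eq:outside}
u^n\le C\sqrt{(\log b_n)/b_n}\quad\text{outside }A^n_{t_n}.
\end{equation}
Integrating against $\mu_n-\nu^n_{t_n}$ shows that $\nu$ is balanced.

Thus $\nu_t$ exists, is unique and is balanced, so it agrees with $\mu$ on $H_t$. Weak limits of balanced measures are balanced, so $\nu_t$ and $u_t$ are continuous in $t$. They are increasing because $\I(k)$ and $U_k$ are. As the sequence $t_n$ and the outcomes were arbitrary, $\nu^n_t\to\nu_t$ and $u^n\to u_t$ uniformly in $t$ on the events of Lemma \ref{lem:odometer}. The inner bound now follows from \eqref{eq:outside}.
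\end{proof}

\section{Upper bound}\label{sec:upper}

\subsection{Absence of thin tentacles}

Let $\rho$ be a metric on the vertices in which neighbors are at distance at most one. Both $\Reff$ and the lattice distance qualify. A walk from $x$ \emph{escapes to distance $r$ in $S$} if it visits a vertex $y$ with $\rho(x,y)>r$ no later than its exit time from $S$. The \emph{trapping radius} $\lambda(m)$ is the least $r$ for which this has probability at most $1/8$, for every $x$ and every $S$ with $|S|\le m$.

The next proof follows the shell-by-shell arguments of \cite{JLS,AG,DLYY}. Balls $B(z,s)$ in this subsection are closed $\rho$-balls.

\begin{lem}\label{lem:tentacle}
On a connected graph with $N\ge2$ vertices, let $J\ge1$ and
\[
s=32\log N+\sum_{j=1}^J\bigl(2\lambda(2^j)+2\bigr).
\]
With probability at least $1-N^{-2}$, for every $k$ and every $z\in\I(k)$ with $\rho(z,o)>s$, we have $|\I(k)\cap B(z,s)|>2^J$.
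\end{lem}

\begin{proof}
Fix $z$ with $\rho(z,o)>s$. Put $s_J=s$, $s_{j-1}=s_j-2\lambda(2^j)-2$ and $B_j=B(z,s_j)$. We claim that, outside an event of probability $\exp(-2^j/8)$, for all $k$
\begin{equation}\label{eq:halve}
|\I(k)\cap B_j|\le2^j\quad\Longrightarrow\quad|\I(k)\cap B_{j-1}|\le2^{j-1}.
\end{equation}

Write $\lambda=\lambda(2^j)$. Call particle $i$ a \emph{trial} if $|\I(i-1)\cap B_j|\le2^j$ and the particle enters $B(z,s_j-\lambda-1)$ no later than it stops. The ball of radius $\lambda$ around its entry point lies in $B_j\setminus B_{j-1}$. The trial is a \emph{success} if the particle stops before leaving this ball. By the definition of $\lambda$ with $S=\I(i-1)\cap B_j$, each trial fails with probability at most $1/8$, given the past.

If \eqref{eq:halve} is violated at time $k$, there have been at most $2^j$ successes and more than $2^{j-1}$ failures. So at least a third of the first $3\cdot2^{j-1}$ trials failed. Hoeffding's inequality proves the claim.

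The implication \eqref{eq:halve} is trivial when $2^{j-1}\ge N$. By a union bound, with probability at least $1-N^{-2}$ it holds for all $z$ and all $j\le J$ with $2^j\ge32\log N$. Suppose then that $z\in\I(k)$ and $|\I(k)\cap B_J|\le2^J$. Iterating, we find $j$ with $|\I(k)\cap B_j|<32\log N\le s_j$. But $\I(k)$ contains a path from $z$ to $o$, and this path has more than $s_j$ vertices in $B_j$.
\end{proof}

In case (P) we take $\rho(x,y)=|x-y|$ and $L_n=n$. In case (H) we take $\rho=\Reff$ and $L_n=a_n$. In the next two subsections we prove that the trapping radii $\lambda_n$ of $G_n$ satisfy, for every $\eps>0$,
\begin{equation}\label{eq:sum}
\lim_{\delta\to0}\limsup_{n\to\infty}P\Bigl(\sum_{j\ge1:\,2^j\le\delta b_n}\lambda_n(2^j)>\eps L_n\Bigr)=0 .
\end{equation}

\begin{prop}\label{prop:hausdorff}
Put $K_t=\supp\nu_t\cup\{o\}$. Given \eqref{eq:sum}, $K_t$ is almost surely continuous in $t$, and $\sup_td_H(A^n_t,K_t)\to0$ in probability. In case \textup{(P)}, all sets and measures are here replaced by their images in the plane.
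\end{prop}

\begin{proof}
Call a measure $(\eps,\delta)$-\emph{thick} if each point of its support farther than $\eps$ from the root is the center of a closed $\eps$-ball of mass at least $\delta$. Fix $\eps,\eta>0$. Since $\log b_n=o(L_n)$, Lemma \ref{lem:tentacle} and \eqref{eq:sum} give $\delta>0$ such that, for large $n$, all the $\nu^n_t$ are $(\eps,\delta)$-thick with probability at least $1-\eta$.

Thickness passes to weak limits. Pass to a subsequence along which the convergence in Theorem \ref{thm:general} is almost sure. By Fatou's lemma, all the $\nu_t$ are $(\eps,\delta)$-thick with probability at least $1-\eta$.

If two thick measures are at Prokhorov distance less than $\eps\wedge\delta$, then their supports, with the roots added, are within $2\eps$ of each other, up to the distance between the roots. Apply this to the pair $\nu^n_t,\nu_t$ for the convergence, and to the pair $\nu_s,\nu_t$ for the continuity.
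\end{proof}

\subsection{Trapping in the plane}\label{sub:trap}

Call a box of side $12\ell$ $(\theta,\delta)$-\emph{trapping} if the following holds for all its vertices $x$ and all sets $S$ with $|S|\le\delta b_\ell$. The walk from $x$, on the cluster of $x$ in the box, escapes to distance $\ell$ in $S$ with probability at most $\theta$. This event depends only on the colors in the box.

\begin{lem}\label{lem:box}
For all $\theta,\eta>0$ there are $\delta>0$ and $\ell_0$ such that, for $\ell\ge\ell_0$, a box of side $12\ell$ is $(\theta,\delta)$-trapping with probability at least $1-\eta$.
\end{lem}

\begin{proof}
Only clusters of diameter greater than $\ell$ matter, and by (P2) their number is tight. So it suffices to treat the $m$-th cluster of $D_n$, $n=12\ell$, for fixed $m$. Use the almost sure coupling in (P1).

By the convergence of $\pi_n$, there is a random $r>0$ such that, for large $n$, $|x-w|>\ell$ implies $R_n(x,w)\ge2r$. Let $0<\gamma<r$. Since $\mu$ has full support, there is a random $\delta>0$ such that, for large $n$, every $R_n$-ball of radius $\gamma$ has more than $\delta b_\ell$ vertices.

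Given $x$ and $S$, we can therefore choose $y\notin S$ with $R_n(x,y)\le\gamma$. To escape, the walk must hit $W=\{w:|x-w|>\ell\}$ before $y$. By \eqref{eq:hit} this has probability at most $2p\sqrt{\gamma/r}$, where $p$ is bounded in $n$ and does not depend on $\gamma$. For small $\gamma$ this is at most $\theta$. So almost surely some $\delta>0$ works for all large $n$, and the lemma follows.
\end{proof}

For $\ell\le n/12$, cut $D_n$ along the grid $\ell\mathbb Z^2$ into \emph{cells}. To each cell $Q$ assign a box $\hat Q\subset D_n$ of side $12\ell$ that contains all vertices of $D_n$ within $5\ell$ of $Q$. From a vertex within $3\ell$ of $Q$, the walks in $D_n$ and in $\hat Q$ agree until they have moved farther than $\ell$.

\begin{proof}[Proof of \eqref{eq:sum} in case \textup{(P)}]
Call $Q$ bad if $\hat Q$ is not $(1/8,\delta_0)$-trapping. Bad cells form a finitely dependent process. By Lemma \ref{lem:box} and a Peierls bound, we can fix $\delta_0$ and $\ell_0$ so that, for $\ell\ge\ell_0$, a path of $h$ distinct touching bad cells exists with probability at most $C(n/\ell)^2e^{-h}$. Taking $h=\lceil C\log(n/\ell)\rceil$ makes this at most $\ell/n$.

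If there is no such path, a walk cannot move farther than $(h+1)\ell$ without visiting a cell that is not bad. The strong Markov property at the first such visit gives
\begin{equation}\label{eq:planar}
\lambda_n(\delta_0b_\ell)\le(h+2)\ell\le C\ell\log(n/\ell).
\end{equation}
For small $\beta>0$, with probability at least $1-2\beta$ this holds for all powers of two $\ell\in[\ell_0,\beta n]$, and for all clusters of $D_n$ at once.

Since $\alpha$ is decreasing, $b_{2\ell}\le4b_\ell$, and the largest such $\ell$ has $b_\ell\ge\beta^2b_n/4$. Bound each $\lambda_n(2^j)$ by \eqref{eq:planar}, using the least such $\ell$ with $\delta_0b_\ell\ge2^j$. Each $\ell$ is used a bounded number of times. So for $\delta=\delta_0\beta^2/4$ the sum in \eqref{eq:sum} is at most $Cn\beta\log(1/\beta)$.
\end{proof}

\subsection{Trapping in high dimensions}

We first bound the volume of all small balls from below, using the thin level argument of Kozma and Nachmias \cite{KN}.

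\begin{lem}\label{lem:mass}
In case \textup{(H)}, for every $\eta>0$ there is $\kappa>0$ such that, for large $n$, with probability at least $1-\eta$, every $R_n$-ball of radius $s\le1$ has $\mu_n$-mass at least $\kappa s^5$.
\end{lem}

\begin{proof}
We work first without conditioning. For every subgraph $G$ and vertex $y$,
\begin{equation}\label{eq:thin}
P\bigl(\partial B_G(y,3r)\ne\emptyset,\ |B_G(y,3r)|\le m\bigr)\le Cm/r^3 .
\end{equation}
To see this, explore the cluster of $y$ level by level. It must reach level $r$, which by (H2) has probability at most $C/r$. Some level in $[r,2r]$ must have at most $m/r$ vertices, and we stop at the first one. One of its vertices must then reach distance $r$ through unexplored edges. By (H2) this has conditional probability at most $(m/r)(C/r)$.

Write $B=B_{\mathbb Z^d}$, and let $|x|_\omega$ be the graph distance from $0$ to $x$ in the cluster. Fix $M$. By (H2), for $r\le n$ there is a residue class of levels $h$ modulo $r$ over which $\sum_{h\le Mn}E|\partial B(0,h)|\le CMn/r$.

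Suppose $4r\le|x|_\omega\le Mn$ and $|B(x,7r)|\le m$. A geodesic from $0$ to $x$ has a vertex $y$ at a level $h$ of this class with $3r\le|x|_\omega-h<4r$. Let $G$ consist of the edges with no endpoint in $B(0,h-1)$. These edges are unexplored when level $h$ is reached, and the event in \eqref{eq:thin} holds for $G$ and $y$. So such an $x$ exists with probability at most $CMnm/r^4$.

Conditioning on the size of the cluster multiplies probabilities by at most $Cn$. With $m=\kappa r^5/n^3$ we get the bound $CM\kappa r/n$, whose sum over powers of two $r\le n$ is at most $CM\kappa$. By (H2), the conditional probability that some vertex has $|x|_\omega>Mn$ is at most $C/M$. Choose $M$ large and then $\kappa\le1$ small.

If $|x|_\omega<4r$, then either $B(x,15r)$ is the whole cluster, or it contains $B(x',7r)$ for a vertex with $|x'|_\omega=4r$. So with probability at least $1-\eta$, we have $|B(x,15r)|\ge\kappa r^5/n^3$ for all $x$ and all powers of two $r\le n$. Since $\Reff$ is at most the graph distance, the lemma follows after changing $\kappa$.
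\end{proof}

\begin{proof}[Proof of \eqref{eq:sum} in case \textup{(H)}]
Work on the event of Lemma \ref{lem:mass}, and on the event that $\mu_n(V_n)$ is below a large constant. A packing argument partitions $V_n$ into at most $Cr^{-5}$ sets of $R_n$-diameter at most $r/32$, for each $r\le1$.

Let $|S|\le m$, where $m/b_n$ is small, and put $s=(2m/\kappa b_n)^{1/5}$. Every $x$ has a vertex $y\notin S$ with $R_n(x,y)\le s$. For $2s\le r\le1$, \eqref{eq:hit} shows that the walk escapes to $R_n$-distance $r$ in $S$ with probability at most $C(s/r^{11})^{1/2}$. Hence $\lambda_n(m)\le Ca_n(m/b_n)^{1/55}$, and the sum in \eqref{eq:sum} is at most $Ca_n\delta^{1/55}$.
\end{proof}

\section{Sharpness of the interface}\label{sec:sharp}

Let $Z_t=F\setminus H_t$ be the zero set of $u_t$. We prove that $\nu_t(Z_t)=0$. As in the classical obstacle problem, the reason is that mass cannot be delivered deep into a region where $u_t$ vanishes on most of the space. We need the geometry to be regular only at typical places and scales.

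\subsection{The gasket}

\begin{lem}\label{lem:injective}
Almost surely, $\mu$-almost every $x\in F$ is the only preimage of $\pi(x)$.
\end{lem}

\begin{proof}
Fix $0<\eps<\eta$. Call a vertex $x$ \emph{split} if it is farther than $\eta n$ from the sides of $D_n$, and some $y$ in its cluster has $|x-y|<\eps n$ and path distance more than $4\eta$ from $x$. Then $x$ is joined to distance $\eta n$. Also, no circuit of its color surrounds it between distances $\eps n$ and $\eta n$, since such a circuit would join $x$ to $y$ by a path of smaller diameter.

By Harris's inequality and (P2), $x$ is split with probability at most $C\alpha(\eta n)(\eps/\eta)^c$. So the expected $\mu_n$-mass of split vertices is at most $C(\eta)\eps^c$. The defining conditions are open, so by convergence in the path metric the same bound holds in $F$. Let $\eps\to0$ and then $\eta\to0$.

It remains to note that points mapped to the sides carry no mass. Indeed, for fixed $\eta_0$, the vertices within $\eta n$ of the sides that are joined to distance $\eta_0n$ have expected mass $O(\eta)$.
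\end{proof}

Fix $0<\theta\le1/2$, $\delta>0$ and $M<\infty$. For small $\eps>0$, use the cells of subsection \ref{sub:trap} with $\ell=\lfloor\eps n\rfloor$. Call $Q$ \emph{exceptional} if $\hat Q$ is not $(\theta,\delta)$-trapping or $|V_n\cap Q|>Mb_\ell$. Let $X_{n,\eps}$ be the total $\mu_n$-mass of the exceptional cells, and put $X=\liminf_{i}\liminf_nX_{n,2^{-i}}$.

\begin{lem}\label{lem:exceptional}
For fixed $\theta$, the variable $X$ is as small as we like in probability if $\delta$ is small and $M$ is large.
\end{lem}

\begin{proof}
The set $\pi(F)$ has positive diameter almost surely, so we may restrict to the event that the cluster has diameter at least $\eta_0n$, for a fixed $\eta_0>0$. Let $N_Q$ be the number of vertices of $Q$ joined to distance $\ell$. Let $E_Q$ be the event that $\hat Q$ is not trapping or $N_Q>Mb_\ell$.

Both are determined within distance $12\ell$ of $Q$. If the cluster meets $Q$, there is also a monochromatic crossing from distance $13\ell$ to distance $\eta_0n/4$. That event is independent of $N_Q$ and $E_Q$, and has probability at most $C\alpha(n)/\alpha(\ell)$. By (P4) and the Cauchy--Schwarz inequality, the expectation of $X_{n,\eps}$ on our event is at most
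\[
\frac C{b_n}\Bigl(\frac n\ell\Bigr)^2\frac{\alpha(n)}{\alpha(\ell)}\,b_\ell\max_QP(E_Q)^{1/2}=C\max_QP(E_Q)^{1/2},
\]
where $C$ depends only on $\eta_0$. By Lemma \ref{lem:box} and (P4), this is small when $\delta$ is small, $M$ is large and $n$ is large. Now apply Fatou's lemma twice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(a)} in case \textup{(P)}]
Fix a realization of the converging clusters, a root $o_n\to o$ and a time $t$. We show that
\begin{equation}\label{eq:goal}
\nu_t(Z_t)\le X+242\,\theta\,\mu(F).
\end{equation}
The right side does not depend on $t$ or on the root. So Lemma \ref{lem:exceptional} and $\theta\to0$ will prove (a) for all times and roots at once.

As in the proof of Theorem \ref{thm:general}, choose outcomes of IDLA for which $\nu^n=\nu^n_t$ converges to $\nu_t$ and $u^n=v_k/(a_nb_n)$ converges uniformly to $u_t$. For every $\gamma>0$,
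\begin{equation}\label{eq:portmanteau}
\nu_t(Z_t)\le\liminf_n\nu^n(u^n<\gamma).
\end{equation}
Put $Q^+=\{x:\dist(x,Q)<5\ell\}$. Each vertex lies in at most $121$ of these sets. Call $Q$ \emph{crowded} if $Q^+$ contains more than $\delta b_\ell$ vertices of $V_n$ with $u^n\ge\gamma$. We bound the contributions of four kinds of cells to \eqref{eq:portmanteau}.

\emph{Exceptional cells} contribute at most $X_{n,\eps}$.

\emph{Other cells with $o_n\in Q^+$} contribute at most $121Mb_\ell/b_n$, which by (P3) tends to $121M\eps^{91/48}$.

\emph{Other crowded cells.} Fix $\kappa>0$. By Lemma \ref{lem:injective} there are compact sets $K'\subset Z_t$ and $K''\subset H_t$ with disjoint images and $\mu(F\setminus(K'\cup K''))<\kappa$. Take $\eps$ so small that the images are more than $10\eps$ apart.

First consider cells whose rescaled distance from $\pi(K')$ is at least $\eps$. In the limit they contribute at most $\mu(\{u_t\le\gamma\}\setminus K')$, which is less than $\kappa$ for small $\gamma$. For each of the other cells, $Q^+$ has rescaled distance at least $\eps$ from $\pi(K'')$. Such a cell is crowded and not exceptional, so
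\[
\mu_n(Q)\le(M/\delta)\,\mu_n(Q^+\cap\{u^n\ge\gamma\}).
\]
In the limit these cells contribute at most $121(M/\delta)\mu(H_t\setminus K'')\le121M\kappa/\delta$.

\emph{The remaining cells.} Let $Q$ be one that meets $V_n$. Split the vertices of $V_n$ with $2\ell\le\dist(x,Q)\le4\ell$ into the set $Y$ where $u^n<\gamma$ and the set $S$ where $u^n\ge\gamma$. Since $Q$ is not crowded, $|S|\le\delta b_\ell$. Define $\psi$ on $V_n$ by
\[
\psi=1\text{ on }Q,\qquad\psi=-2\theta\text{ on }Y,\qquad\psi=0\text{ outside }Q^+,
\]
and let $\psi$ be harmonic elsewhere.

Since $\hat Q$ is trapping, a walk from a vertex $x$ with $\dist(x,Q)=3\ell$ hits $Y$ before moving farther than $\ell$ with probability at least $1-\theta$. Hence $\psi(x)\le\theta-2\theta(1-\theta)\le0$. By the maximum principle, $\psi\le0$ wherever $\dist(x,Q)\ge3\ell$. It follows that $\Delta\psi\le0$ outside $Q^+$. Also $\Delta\psi\le0$ on $Q$, where $\psi$ is maximal, and $\Delta\psi\ge0$ on $Y$, where it is minimal. So
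\[
\Delta\psi\le0\text{ off }Y,\qquad 2\theta\sum_Y\Delta\psi\le-\sum\psi\,\Delta\psi=\En(\psi).
\]

The set $Q$, the annulus containing $Y$, and the complement of $Q^+$ are at lattice distance at least $\ell$ from each other. By the convergence of $\pi_n$, their $R_n$-distances are bounded below. Lemma \ref{lem:cutoff} and Dirichlet's principle then give $a_n\En(\psi)\le C$, where $C$ depends on $\eps$ and the realization, but not on $n$ or $\gamma$. We test \eqref{eq:poisson} against $\psi$, using $\psi(o_n)=0$ and $u^n\ge0$:
\[
\nu^n(Q)-2\theta\mu_n(Q^+)\le\int\psi\,d\nu^n=a_n\sum u^n\Delta\psi\le\gamma a_n\sum_Y\Delta\psi\le\frac{C\gamma}{2\theta}.
\]
The number of cells is bounded in $n$. So the remaining cells contribute at most $242\,\theta\mu_n(V_n)+C'\gamma$, with $C'$ independent of $n$ and $\gamma$.

Add the four bounds. Let $n\to\infty$, then $\gamma\to0$, then $\eps=2^{-i}\to0$, and finally $\kappa\to0$. This gives \eqref{eq:goal}.
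\end{proof}

\subsection{The continuum random tree}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(a)} in case \textup{(H)}]
The measure $\mu$ has full support and is carried by the leaves. For a leaf $x$, let $z_s$ be its ancestor at distance $s$. Let $T(s)$ be the component of $F\setminus\{z_s\}$ containing $x$, and put $m(s)=\mu(T(s))$.

We first show that almost surely, $\mu$-almost every $x$ has the following property. For every $\delta>0$ there are $c>0$ and arbitrarily small $s$ with
\begin{equation}\label{eq:scale}
m(s)\le2m(s/2),\qquad\mu\{y\in T(s):R(y,z_s)\le\delta s\}\ge c\,m(s).
\end{equation}
Under It\^o's measure, with $x$ sampled from $\mu$, Bismut's decomposition \cite{DLG} describes the tree given the height of $x$. The subtrees attached to the segment from $o$ to $x$ form a homogeneous Poisson process. By Brownian scaling, the probability of \eqref{eq:scale} does not depend on $s$. The first inequality has probability $1/2$ by symmetry, so for small $c$ both hold with probability at least $1/4$. The event depends only on the subtrees attached within distance $s$ of $x$. By Kolmogorov's zero-one law it occurs for infinitely many $s=2^{-j}$. It is enough to consider rational $\delta$.

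Next, the components $T(s)$, over all $x$ and $s$, are open sets, and any two are nested or disjoint. So they satisfy the weak $(1,1)$ maximal inequality. They shrink to $x$ when $x$ is a leaf, so Lebesgue's differentiation theorem holds along them. Fix $t$ and put $f=d\nu_t/d\mu$. If $\nu_t(Z_t)>0$, we can therefore find $x\in Z_t$ with the property above, with $f(x)>0$, and with
\begin{equation}\label{eq:density}
\nu_t(T(s))/m(s)\to f(x),\qquad\mu(T(s)\cap H_t)/m(s)\to0\qquad(s\to0).
\end{equation}

On a tree, $g(x,y)$ is the length of the common part of the segments from $o$ to $x$ and to $y$. Take $\delta<f(x)/8$ and a small $s$ satisfying \eqref{eq:scale}. Since $u_t(x)=0$,
\[
u_t(z_s)=\int_0^s\nu_t(T(s'))\,ds'\ge\frac s2\,\nu_t(T(s/2))\ge\frac{f(x)}8\,s\,m(s).
\]
For $y\in T(s)$ with $R(y,z_s)\le\delta s$, the same description of $g$ gives $u_t(z_s)-u_t(y)\le\delta s\,m(s)$. So all such $y$ lie in $H_t$. Then $\mu(T(s)\cap H_t)\ge c\,m(s)$, contradicting \eqref{eq:density}.
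\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(b)}]
By (a) and the full support of $\mu$, $\supp\nu_t=\overline{H_t}$. This set contains $o$. Indeed $H_t$ is not empty, and $u_t$ is maximal at $o$ because $\Phi_{\nu_t}\ge0=\Phi_{\nu_t}(o)$. So $K_t=\overline{H_t}$, and Proposition \ref{prop:hausdorff} applies. In case (H), the statement about the images follows from the convergence of $\pi_n$.
\end{proof}

Note that $\mu$ has no atoms, since the sets $H_t$ increase and $\mu(H_t)=t$ for all $t\le\mu(F)$.

\section{The incipient infinite cluster}\label{sec:iic}

A large critical cluster seen from a typical vertex looks like the IIC, as in J\'arai \cite{Jar}. We use this to transfer Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:iic}]
Let $M$ be large and put $n=\lfloor Mr_k\rfloor$. By (P3), $k/b_n\to t=M^{-91/48}$. Fix a continuous function $w_1:\mathbb R^2\to[0,1]$, not identically zero and supported in $[1/3,2/3]^2$. Let $w_2$ equal $0$ on $[0,1/8]$ and $1$ on $[1/4,\infty)$, and be linear in between. For $x\in D_n$, let $\mathrm{rad}(x)$ be the largest distance from $x$ to a vertex of its cluster. Put
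\[
W_n(x)=w_1(x/n)\,w_2(\mathrm{rad}(x)/n).
\]
Let $P^*_n$ be the law of a configuration and a root $x$, weighted by $W_n(x)$ and normalized. The variable $b_n^{-1}\sum_xW_n(x)$ has mean bounded below, and by (P4) it has bounded second moment. So for every event $E$ of the configuration,
\begin{equation}\label{eq:tilt}
P_n^*(E)\le CP(E)^{1/2}.
\end{equation}
Let $\mathcal Y_k$ be the pair in the theorem, with the aggregate centered at the root.

\emph{Comparison with the IIC.} Exchange the colors if necessary so that the root is open. Within distance $n/4$ of the root, the law $P_n^*$ is then a mixture of the laws $P_s$ with $n/8\le s\le n/4$. By (P5), it can be coupled with the IIC to agree within distance $\eps n$, except with probability $C\eps^c$.

The estimate \eqref{eq:sum} was proved for all clusters of $D_n$ at once, and by \eqref{eq:tilt} it also holds under $P^*_n$. Take $M$ so large that $t$ is less than half the corresponding $\delta$. Then Lemma \ref{lem:tentacle} shows that, with $P_n^*$-probability close to one, $\I(k)$ stays within $\eps n/2$ of the root. When both events occur, the same walks build the same aggregate in the two environments. Thus for each $\eta>0$ there is $M$ such that, for all large $k$, the laws of $\mathcal Y_k$ on the IIC and under $P^*_n$ are within $\eta$ in total variation.

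\emph{Convergence under $P_n^*$.} Fix $M$ and a bounded continuous function $\Psi$. Let $o^m_n$ be a uniform vertex of the $m$-th cluster $V_n^m$, and start IDLA there. Then
\[
E_n^*\Psi(\mathcal Y_k)=\frac{\sum_mE\bigl[b_n^{-1}|V^m_n|\,W_n(o_n^m)\,\Psi(\mathcal Y_k)\bigr]}{\sum_mE\bigl[b_n^{-1}|V^m_n|\,W_n(o_n^m)\bigr]} .
\]
We may couple $o^m_n$ to converge to a point sampled from $\mu/\mu(F)$. The weight $W_n(o^m_n)$ then converges as well. By Theorems \ref{thm:general} and \ref{thm:main}, $\mathcal Y_k$ converges in probability to the pair
\[
\bigl(\pi(\overline{H_t}),\ t^{-1}\pi_*(\mu|_{H_t})\bigr),
\]
centered at $\pi(o)$ and dilated by $M$. By (P4) the integrands are uniformly integrable, so each term converges. By (P2) and (P4), the tails of the sums over $m$ are small uniformly in $n$. Hence the law of $\mathcal Y_k$ under $P^*_n$ converges.

\emph{Conclusion.} The two steps show that the laws of $\mathcal Y_k$ on the IIC form a Cauchy sequence in the Prokhorov metric. So they converge, to the law of a pair $(\mathcal K,\mathfrak m)$. For every $\eta$, this law is within $\eta$ in total variation of a mixture of rescaled harmonic balls. Each of those sets is the support of its measure, and the measure has no atoms, by Lemma \ref{lem:injective} and because $\mu$ has none. So the same is true of $(\mathcal K,\mathfrak m)$.

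Let $x\ne0$, and suppose that the cluster of $0$ comes within $\delta r_k$ of $r_kx$. Then there is an open crossing of the annulus around $r_kx$ with radii $\delta r_k$ and $|x|r_k/4$. A path from $0$ to a large distance $s$ also gives crossings from $0$ to $|x|r_k/2$ and from $2|x|r_k$ to $s$. The three crossings use disjoint regions. By (P2) and (P3), the first has $P_s$-probability at most $C(\delta/|x|)^c$. Letting $s\to\infty$, $k\to\infty$ and $\delta\to0$ gives $P(x\in\mathcal K)=0$. Since $\mathcal K\ne\{0\}$, it is not deterministic.

Finally, the comparison step applies equally to two aggregates on one cluster, so it suffices to prove the last assertion under $P^*_n$. There both rescaled aggregates converge to the same set. With probability tending to one, both contain the set $\{x\in V_n:u_t(x)>\gamma\}$. Its lower limiting mass is at least $\mu(u_t>\gamma)$, and by Theorem \ref{thm:main}(a) this tends to the full mass of either aggregate as $\gamma\to0$.
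\end{proof}

\end{document}
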